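\documentclass{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumerate,amsmath}

\newtheorem*{Lem}{Lemma}
\newtheorem*{Def}{Definition}
\newtheorem*{Prop}{Proposition}
\newtheorem*{Cor}{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}

\numberwithin{equation}{subsection}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\av}{\alpha^{\vee}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\mathrm{GL}}
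\newcommand{\nrd}{\operatorname{Nrd}}

\begin{document}

\title[A duality for all reductive $p$-adic groups]{A M{\oe}glin--Vign\'eras--Waldspurger duality for all reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $p$-adic classical group, the involution of M{\oe}glin, Vign\'eras and Waldspurger gives an exact contravariant functor that fixes every irreducible smooth representation. Many reductive groups have no such involution. We show that such a functor exists nonetheless, for every connected reductive group over a non-archimedean local field and, in characteristic zero, for every finite central cover. It commutes with Jacquet functors and exchanges induction from opposite parabolic subgroups. In particular, $\Ext^i(\pi,\pi')$ and $\Ext^i(\pi',\pi)$ have the same dimension for all irreducible $\pi$ and $\pi'$. The functor is anti-linear. It can be made linear for $\GL_n(D)$ and for the quaternionic unitary groups, but not in general.
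\end{abstract}

\maketitle

\section*{Introduction}

We construct, for every reductive $p$-adic group, a substitute for the involution of M{\oe}glin, Vign\'eras and Waldspurger. An involution $\iota$ of such a group is called \emph{dualizing} if $\pi\circ\iota$ is isomorphic to the contragredient $\pi^\vee$ for each irreducible smooth representation $\pi$. Gelfand and Kazhdan found one for $\GL_n$ \cite{GK}, and M{\oe}glin, Vign\'eras and Waldspurger found one for each classical group \cite{MVW}. Roche and Vinroot derived the latter result from a factorization theorem and extended it to similitude groups \cite{RV}. For the metaplectic group, see \cite{TT}.

Every real reductive group has a dualizing involution \cite{Ad}, but many $p$-adic groups do not. There is none for $\GL_n(D)$ when the division algebra $D$ has degree greater than two (\cite{RV} \S8), or for the split groups of type $G_2$, $F_4$ and $E_8$ \cite{Ad, Pr}. The conjugacy statement behind the classical case fails for quaternionic unitary groups \cite{LST}, and there are negative results for Kazhdan--Patterson covers \cite{ABPTV}. Many applications, however, use $\iota$ only through the functor $\pi\mapsto(\pi\circ\iota)^\vee$, which reverses arrows and fixes irreducible representations. We show that a functor with these properties always exists.

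To state this precisely, let $F$ be a non-archimedean local field and let $G$ be the group of $F$-points of a connected reductive $F$-group. If $F$ has characteristic zero, we also allow $G$ to be a \emph{cover}, that is, a topological central extension of such a group by a finite group. Parabolic and Levi subgroups of a cover are defined by taking inverse images, and unipotent subgroups are lifted canonically. We fix a minimal Levi subgroup $M_0$ and consider only Levi and parabolic subgroups that contain it. For a parabolic subgroup $Q$ with Levi factor $L$, we write $\bar Q$ for its opposite and $i_Q$, $r_Q$ for normalized induction and the normalized Jacquet functor. Let $\Rep(G)$ be the category of smooth complex representations of $G$ of finite length.

\begin{Def}
{\rm A \emph{duality} for $G$ is an exact contravariant functor $\pi\mapsto\pi^\dagger$ from $\Rep(G)$ to itself whose square is isomorphic to the identity and which satisfies $\pi^\dagger\cong\pi$ for every irreducible $\pi$. It is \emph{linear} or \emph{anti-linear} according to its effect on spaces of morphisms.}
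\end{Def}

Our main result is as follows.

\begin{ThmA}
There are anti-linear dualities for $G$ and for its Levi subgroups such that, for every parabolic subgroup $Q$ with Levi factor $L$,
\[
 r_Q(\pi^\dagger)\cong (r_Q\,\pi)^\dagger \quad\text{and}\quad i_Q(\tau^\dagger)\cong (i_{\bar Q}\,\tau)^\dagger,
\]
naturally in $\pi\in\Rep(G)$ and $\tau\in\Rep(L)$.
\end{ThmA}

Thus $\pi\mapsto(\pi^\dagger)^\vee$ is a self-equivalence of $\Rep(G)$ that takes every irreducible representation to its contragredient. The theorem also has consequences that make no mention of the functor.

\begin{Cor}
Let $\pi$ and $\pi'$ be irreducible representations of $G$ and let $\tau$ be an irreducible representation of $L$.
\begin{enumerate}[a.]
\item In the category of smooth representations, $\dim\Ext^i_G(\pi,\pi')=\dim\Ext^i_G(\pi',\pi)$ for all $i$.
\item For each $k$, the $k$-th socle layer of $i_Q\,\tau$ is isomorphic to the $k$-th radical layer of $i_{\bar Q}\,\tau$. In particular, $\pi$ embeds in $i_Q\,\tau$ if and only if it is a quotient of $i_{\bar Q}\,\tau$.
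\item For each $k$, the $k$-th socle layer of $r_Q\,\pi$ is isomorphic to its $k$-th radical layer.
\end{enumerate}
\end{Cor}

\begin{proof}
A duality exchanges the socle and radical series and fixes semisimple representations. This gives b and c. It also gives a for the Yoneda groups of $\Rep(G)$. Now each Bernstein block is the module category of an algebra that is finite over its noetherian center. By the Artin--Rees lemma, the injective hull of a union of representations of finite length is again such a union. Hence the Yoneda groups of $\Rep(G)$ are the groups $\Ext^i_G$.
\end{proof}

For the two families in which \cite{RV} and \cite{LST} find obstructions to a dualizing involution, we can do without complex conjugation.

\begin{ThmB}
Let $G$ be $\GL_n(D)$, for a central division algebra $D$ over $F$, or the isometry group of a non-degenerate hermitian or anti-hermitian form over the quaternion division algebra with its canonical involution. In the second case, assume ${\rm char}\,F\neq2$. Then Theorem~A also holds with linear dualities.
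\end{ThmB}

In general, anti-linearity cannot be avoided: we give a connected reductive group that has no linear duality at all. We also show that part~a of the Corollary fails for $\ell$-modular representations of $G_2(F)$. So Theorem~A, unlike the theorem of Gelfand and Kazhdan, depends on the field of coefficients.

For classical groups the Corollary is a familiar consequence of \cite{MVW}; see \cite{AP} for part~a. For $\GL_n(D)$, the last assertion of part~b is known through the theory of types \cite{MS, LM}. The closest precedent for Theorem~A is the work of Barbasch and Ciubotaru \cite{BC}. They study an anti-linear anti-involution of a graded Hecke algebra which fixes the simple modules with real central character, in analogy with the $c$-invariant forms of \cite{ALTV}. See also \cite{Ch}. This is the model for our functor. When $G$ is not a cover, Solleveld \cite{So}, following Heiermann \cite{He}, has identified the blocks of $\Rep(G)$ with categories of modules over twisted graded Hecke algebras, and one could try to transport the construction of \cite{BC} one block at a time.

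We work instead with intertwining operators, for all parabolic subgroups at once. In essence, $\dagger$ replaces each standard operator $J_{P'|P}$ by $J_{P|P'}$. Compatibility with all the functors $i_Q$ and $r_Q$ is then built in. We need neither a presentation of a Hecke algebra nor a formula for the Plancherel measure, which is why the proof applies to covers. The main step is to show that the rule preserves holomorphy. We do this through a description of morphisms by residues, in the style of Ginzburg, Kapranov and Vasserot \cite{GKV}.

\emph{Organization.} We describe $\Rep(G)$ by means of intertwining operators in \S\S1--3. The functor is constructed in \S4, and in \S5 we show that it fixes irreducible representations. Two applications appear in \S6. Theorem~B is proved in \S7, and \S8 contains the two counterexamples.

\section{Proof of Theorem~A: Initial Setup}

\noindent
\emph{Notation.} We use the geometric lemma, the Bernstein decomposition and Bernstein's second adjointness theorem, which says that $i_P$ is left adjoint to $r_{\bar P}$. See \cite{Re} for these, and \cite{FP} for covers. We fix a special maximal compact subgroup $K$ in good position relative to $M_0$. Thus $G=PK$ for every $P$, and $K$ contains representatives for $N_G(M_0)/M_0$. For a Levi subgroup $L$, we use $K\cap L$ in place of $K$.

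\subsection{}
Let $M$ be a Levi subgroup, let $H_M:M\to\fa_M$ be the Harish-Chandra map and let $M^1$ be its kernel. For a representation $\sigma$ of $M$ and $\mu\in\fa^*_{M,\cx}$, we put $\sigma_\mu=\sigma\otimes e^{\langle\mu,H_M\rangle}$. From each isomorphism class of irreducible unitary cuspidal representations of $M$ we choose one member, together with an invariant inner product. The letter $\sigma$ will denote one of these. Each irreducible cuspidal representation of $M$ is isomorphic to $\sigma_\lambda$ for exactly one $\sigma$ and one real $\lambda\in\fa_M^*$.

A \emph{datum} is a triple $x=(P,\sigma,\lambda)$ in which $P$ is a parabolic subgroup with Levi factor $M$ and $\sigma$ and $\lambda$ are as above. Let $x'=(P',\sigma',\lambda')$ be a second datum. An \emph{arrow} $\bw:x\to x'$ is a pair $(n,t)$, where $n\in G$ carries $(M,\lambda)$ to $(M',\lambda')$ and $t$ is a unitary operator with
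\[
 t\,\sigma(m)=\sigma'(nmn^{-1})\,t,\qquad m\in M.
\]
We identify $(n,t)$ with $(nm,t\sigma(m))$ for $m\in M$, so we may always take $n\in K$. No condition is imposed on $P$ and $P'$. Under componentwise composition the arrows form a groupoid.

We write $w$ for the coset $nM$ that underlies $\bw$, and $W(x,x')$ for the finite set of these cosets. An element $w$ is determined by the isomorphism $\fa_M\to\fa_{M'}$ that it induces. The arrows above $w$ are the multiples $\zeta\bw=(n,\zeta t)$ with $|\zeta|=1$. The set $W(x,x')$ is non-empty exactly when $(M,\sigma_\lambda)$ and $(M',\sigma'_{\lambda'})$ are conjugate. For a given $x$, this holds for only finitely many $x'$.

\subsection{} \label{proj}
Let $\Oo_x$ be the ring of formal power series on $\fa^*_{M,\cx}$ at the point $\lambda$. We write $\fm$ for its maximal ideal and $\Kk_x$ for its field of fractions, and we regard elements of $\fa_M$ as linear functions in $\Oo_x$. Each $w\in W(x,x')$ gives an isomorphism $\Oo_x\to\Oo_{x'}$. Since $\lambda$ is real, conjugation of Taylor coefficients gives an automorphism $f\mapsto\bar f$ of $\Kk_x$. These automorphisms commute with the elements $w$.

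Let $M$ act on $\Oo_x$ through the character $m\mapsto e^{H_M(m)}$, and set
\[
 \Pi_x=i_P(\sigma\otimes\Oo_x).
\]
Restriction to $K$ identifies $\Pi_x$ with $V_x\otimes\Oo_x$, where $V_x={\rm Ind}_{P\cap K}^K\,\sigma$. We give $\Pi_x$ the $\fm$-adic topology. For $\pi\in\Rep(G)$, put
\[
 E_x(\pi)=\varinjlim_k\,\Hom_G(\Pi_x/\fm^k\Pi_x,\pi).
\]

\begin{Lem}
The functor $E_x$ is exact, and $\dim E_x(\pi)$ is the multiplicity of $\sigma_\lambda$ in $r_{\bar P}\,\pi$.
\end{Lem}

\begin{proof}
By second adjointness we may assume $G=M$. The restriction of $\sigma$ to $M^1$ is projective. Hence
\[
 \pi\longmapsto\Hom_M(\sigma\otimes\cx[M/M^1],\pi)=\Hom_{M^1}(\sigma,\pi)
\]
is an exact functor to finite-dimensional $\cx[M/M^1]$-modules. The ring $\Oo_x$ is the completion of $\cx[M/M^1]$ at a maximal ideal, and $E_x(\pi)$ is the corresponding generalized eigenspace. So $E_x$ is exact. If $\pi$ is irreducible, then a subgroup of finite index in $M/M^1$, the image of the center, acts by scalars. The module is then semisimple and $E_x(\pi)=\Hom_M(\sigma_\lambda,\pi)$.
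\end{proof}

\subsection{} \label{morita}
Let $\Pc$ be the category whose objects are the $\Pi_x$ and whose morphisms are the continuous $G$-maps. By a \emph{$\Pc$-module} we mean a contravariant linear functor from $\Pc$ to vector spaces, of finite total dimension. Such a module is automatically continuous, as the maximal ideal of each $\Oo_x$ acts nilpotently.

By Lemma~\ref{proj}, the $\Pi_x$ are projective pro-objects of $\Rep(G)$, and every irreducible representation is a quotient of one of them. Morita theory for categories whose objects have finite length (\cite{Ga} Chap.~IV) therefore shows that
\[
 \pi\longmapsto E(\pi)=(E_x(\pi))_x
\]
is an equivalence from $\Rep(G)$ to the category of $\Pc$-modules. In particular, if $\pi$ is irreducible and $E_x(\pi)\neq0$, then $E_x(\pi)$ is a simple $\End(\Pi_x)$-module, and this module determines $\pi$ among irreducible representations.

\section{Proof of Theorem~A: Intertwining Operators}

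\subsection{} \label{J}
For an arrow $\bw=(n,t):x\to x'$ with $n\in K$, we write $wP=nPn^{-1}$ and define an isomorphism
\[
 T_\bw:\Pi_x\longrightarrow\Pi_{(wP,\sigma',\lambda')},\qquad (T_\bw\varphi)(g)=(t\otimes w)\,\varphi(n^{-1}g).
\]
It depends only on $\bw$. The same formula makes sense for a fixed value of the parameter.

Let $\Sigma(P)$ be the set of reduced roots of the split center of $M$ in $P$. A \emph{root} will mean an element of $\pm\Sigma(P)$. A root $\alpha$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. We let $\av\in\fa_M$ be the element that vanishes on $\fa^*_{M_\alpha}$ and satisfies $\av(\alpha)=2$. The group $N_{M_\alpha}(M)/M$ has order at most two. Its non-trivial element, if there is one, is a reflection $s_\alpha$ with $s_\alpha\av=-\av$.

For $P=MU$ and $P'=MU'$, let $J_{P'|P}:i_P\,\sigma_\mu\to i_{P'}\,\sigma_\mu$ be the standard operator, defined by integration over $U'\cap\bar U$ and meromorphic continuation. We use products of measures on root subgroups, each giving volume one to the intersection with $K$. We need the following facts (\cite{Wa} \S\S IV.1--3, and \cite{Li} \S2 for covers).
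\begin{enumerate}[(J1)]
\item The operator $J_{P'|P}$ is a rational function of the unramified character. It commutes with the operators $T_\bw$ and with induction in stages.
\item Along any minimal gallery from $P$ to $P'$, it factors into operators induced from the standard operators $J_\alpha$ of the groups $M_\alpha$, one for each $\alpha\in\Sigma(P)\smallsetminus\Sigma(P')$. In the compact picture, $J_\alpha$ depends only on $z=\av(\mu)$.
\item We have $J_{-\alpha}J_\alpha=j_\alpha$ for a non-zero scalar function $j_\alpha=j_{-\alpha}$ of $\mu$. For imaginary $\mu$, the operators $J_\alpha$ and $J_{-\alpha}$ are adjoint.
\end{enumerate}

\subsection{} \label{rankone}
The next lemma goes back to Harish-Chandra (compare \cite{He} \S1). We include a proof, which is equally valid for covers.

\begin{Lem}
The operator $J_\alpha$ is non-zero wherever it is holomorphic. Its only possible real pole is a simple pole at $z=0$, and this can occur only if $s_\alpha$ exists and fixes $\sigma$. Suppose that $s_\alpha$ exists and fixes $\sigma$, and let $\bs$ be an arrow above it. Then the leading coefficient of $J_\alpha$ at $z=0$ is a multiple of $T_\bs$ if and only if $J_\alpha$ has a pole there.
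\end{Lem}

\begin{proof}
We may assume that $G=M_\alpha$, that $J_\alpha=J_{\bar P|P}$ and that $\mu=z\alpha/2$. On functions $\varphi$ supported in the open cell $P\bar U$, the integral that defines $(J_\alpha\varphi)(1)$ converges for every $z$ and is not identically zero. On the other hand, $(T_\bs\varphi)(1)=0$ for such $\varphi$. Hence a holomorphic value of $J_\alpha$ is non-zero and is not a multiple of $T_\bs$.

Suppose there is a pole of order $k\geq1$ at a real point $z_0$, and put $S=\cx[z]/(z-z_0)^k$. Then $\varphi\mapsto(z-z_0)^k(J_\alpha\varphi)(1)$ defines an $S$-linear $M$-map
\[
 r_{\bar P}\,i_P(\sigma_\mu\otimes S)\longrightarrow\sigma_\mu\otimes S.
\]
It is non-zero modulo $z-z_0$, and it vanishes on the contribution of the open cell. Since $\sigma$ is cuspidal, the geometric lemma shows that $s_\alpha$ exists and that the map factors through the quotient $(s_\alpha\sigma)_{-\mu}\otimes S$ given by evaluation at a representative of $s_\alpha^{-1}$.

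Choose a central element $a$ of $M$ with $h=\langle\alpha,H_M(a)\rangle\neq0$. Comparing central characters, we find that $e^{zh}$ is equal in $S$ to a constant of absolute value one. This forces $z_0=0$ and $k=1$. By Schur's lemma and Frobenius reciprocity, $s_\alpha\sigma\cong\sigma$ and the residue is a multiple of $T_\bs$.
\end{proof}

\subsection{} \label{normalize}
Fix $\sigma$ and $\lambda$. We call a root $\alpha$ \emph{singular} if $\av(\lambda)=0$ and $J_\alpha$ has a pole at $z=0$. By (J3), $-\alpha$ is then singular too. Define $\nu_\alpha,c_\alpha\in\Kk_x^\times$ by the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c}
 & \nu_\alpha & c_\alpha\\ \hline
 \av(\lambda)>0 & j_\alpha & (\av-\av(\lambda))^{m}\\
 \av(\lambda)<0 & 1 & 1\\
 \av(\lambda)=0,\ \alpha\text{ not singular} & \sqrt{j_\alpha} & 1\\
 \alpha\text{ singular} & \sqrt{-(\av)^2j_\alpha}\,\big/\av & 1/\av
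\end{array}
\]
Here $m\geq 0$ is the order of $j_\alpha$ at $z=\av(\lambda)$. By (J3) and Lemma~\ref{rankone}, each function under a square root is holomorphic and positive at $\lambda$. We take the square root that is positive there. In all cases,
\[
 \nu_\alpha\nu_{-\alpha}=j_\alpha,\qquad \nu_\alpha/c_\alpha\in\Oo_x^\times,\qquad \bar c_\alpha=c_\alpha.
\]
These choices depend only on $M_\alpha$, and they are preserved by arrows.

Let $\nu_{P'|P}$ and $c_{P'|P}$ be the products of the $\nu_\alpha$ and of the $c_\alpha$ over $\Sigma(P)\smallsetminus\Sigma(P')$. Let $c_P$ be the product of the $c_\alpha$ over $\Sigma(P)$, so that
\begin{equation} \label{cP}
 c_{P'}/c_P=c_{P|P'}/c_{P'|P}.
\end{equation}
Put $R_{P'|P}=\nu_{P'|P}^{-1}J_{P'|P}$. By (J2) and (J3), $R_{P''|P'}R_{P'|P}=R_{P''|P}$ when $P''$ is adjacent to $P'$, and hence in general. For an arrow $\bw:x\to x'$, we define
\[
 R_\bw=R_{P'|wP}\,T_\bw:V_x\otimes\Kk_x\longrightarrow V_{x'}\otimes\Kk_{x'}.
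\]
These $G$-maps satisfy
\begin{equation} \label{relations}
 R_{\bw'}R_\bw=R_{\bw'\bw},\qquad R_\bw\,f=w(f)\,R_\bw,\qquad R_{\zeta\bw}=\zeta R_\bw .
\end{equation}

We write $[R_\bw]:V_x\to V_{x'}\otimes\Kk_{x'}$ for the restriction of $R_\bw$ to $V_x$, and we think of it as a matrix over $\Kk_{x'}$. A \emph{divisor} is a prime ideal $\p$ of height one in $\Oo_{x'}$. It is \emph{singular} if $\p=(\av)$ for a singular root $\alpha$. A function or matrix is \emph{integral at} $\p$ if its entries lie in the localization of $\Oo_{x'}$ at $\p$.

\begin{Lem}
Let $\bw:x\to x'$ be an arrow and let $\p$ be a divisor.
\begin{enumerate}[a.]
\item If $\p=(\av)$ for a root $\alpha$, then $[R_\bw]$ and its inverse are integral at $\p$.
\item If $\p$ is not singular, then $c_{P'|wP}\,[R_\bw]$ is integral at $\p$ and non-zero modulo $\p$.
\end{enumerate}
\end{Lem}

\begin{proof}
The matrix of $T_\bw$ is constant and invertible. By (J2), the operator $R_{P'|wP}$ is a product of operators induced from the $R_\alpha=\nu_\alpha^{-1}J_\alpha$. Both $R_\alpha$ and its inverse $R_{-\alpha}$ are Laurent series in $t_\alpha=\av-\av(\lambda')$. So $R_\alpha$ and $c_\alpha$ are invertible at every divisor other than $(t_\alpha)$. Distinct factors give distinct divisors, so at most one factor needs attention.

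Suppose then that $\p=(t_\alpha)$. If $\av(\lambda')=0$, the table and Lemma~\ref{rankone} show that $R_{\pm\alpha}$ are integral. If $\alpha$ is not singular, then $c_\alpha R_\alpha$ is a unit times $J_\alpha$, which is holomorphic and non-zero at $\lambda'$.
\end{proof}

\subsection{} \label{reflections}
Suppose $s\in W(x,x)$ acts on $\fa_M$ as a reflection. The centralizer of its fixed hyperplane is a Levi subgroup in which $M$ is maximal. Thus $s=s_\alpha$ for a root $\alpha$ with $\av(\lambda)=0$. Conversely, $s_\alpha\in W(x,x)$ for every singular $\alpha$, by Lemma~\ref{rankone}. Note that $s_\alpha$ acts trivially on the residue field of $(\av)$.

\begin{Lem}
Let $s_\alpha\in W(x,x)$.
\begin{enumerate}[a.]
\item If $\alpha$ is not singular and $\bs$ lies above $s_\alpha$, then $[R_\bs]$ is not scalar modulo $(\av)$.
\item If $\alpha$ is singular, there is a unique arrow $\bs_\alpha$ above $s_\alpha$ with $[R_{\bs_\alpha}]\equiv1$ modulo $(\av)$. It satisfies $\bs_\alpha^2=1$, and $\bw\bs_\alpha\bw^{-1}=\bs_{w\alpha}$ for every arrow $\bw:x\to x'$.
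\end{enumerate}
\end{Lem}

\begin{proof}
Let $\bs$ lie above $s_\alpha$. By (\ref{relations}) and Lemma~\ref{normalize}a,
\begin{equation} \label{conj}
 [R_{\bw\bs\bw^{-1}}]\equiv[R_\bw]\cdot w[R_\bs]\cdot[R_\bw]^{-1}\pmod{w\av}.
\end{equation}
Taking $\bw=(1,1)$ and varying $P'$, we may assume that $P$ lies in a parabolic subgroup with Levi factor $M_\alpha$. Then $R_\bs$ is induced from $M_\alpha$. By Lemma~\ref{rankone}, its reduction modulo $(\av)$ is a constant matrix, which is scalar exactly when $\alpha$ is singular. The scalar has absolute value one, since $\bs^2$ is a scalar of absolute value one. This gives the existence and uniqueness of $\bs_\alpha$, and also $\bs_\alpha^2=1$. The last assertion follows from (\ref{conj}).
\end{proof}

\section{Proof of Theorem~A: Morphisms and Residues}

\subsection{} \label{codim}
We first settle a question of commutative algebra. Fix $x$ and $x'$ with $W=W(x,x')$ non-empty.

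\begin{Lem}
Let $a_w$ $(w\in W)$ be matrices of the same shape over $\Kk_{x'}$, and let $\p$ be a divisor. The sum $\sum_w w(h)\,a_w$ is integral at $\p$ for all $h\in\Oo_x$ if and only if the following holds for all $w$.
\begin{enumerate}[a.]
\item If $\p=(\av)$ for a reflection $s_\alpha\in W(x',x')$, then $\av a_w$ and $a_w+a_{s_\alpha w}$ are integral at $\p$.
\item If $\p$ is not of this form, then $a_w$ is integral at $\p$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\Oo_\p$ be the local ring at $\p$. It is enough to determine the $\Oo_\p$-subalgebra $\mathcal C$ of $\prod_{w\in W}\Oo_\p$ spanned by the vectors $(w(h))_w$.

Call $w$ and $w'$ equivalent if $w(h)\equiv w'(h)$ modulo $\p$ for all $h$. In that case $(w'w^{-1}-1)\fa_{M'}\subset\p$. A principal prime ideal contains at most one line of linear forms. So either $w'=w$, or $w'=s_\alpha w$ and $\p=(\av)$. The equivalence classes are therefore the pairs $\{w,s_\alpha w\}$ in case~a and single elements in case~b.

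If $w$ and $w'$ are inequivalent, then $\mathcal C$ contains a vector equal to $1$ at $w$ and to $0$ at $w'$. Taking products, we obtain $e_w\in\mathcal C$ that equals $1$ at $w$ and vanishes outside the class of $w$. In case~b, it follows that $\mathcal C$ is the whole product. In case~a, the idempotent of the class of $w$ is $e_w+e_{s_\alpha w}-e_we_{s_\alpha w}\in\mathcal C$. The corresponding factor of $\mathcal C$ consists of pairs that are congruent modulo $\p$, and it contains $(1,1)$ and $(\av,-\av)$. It is therefore spanned by $(1,1)$ and $(\av,0)$.
\end{proof}

\subsection{} \label{residues}
We now consider sums
\[
 \phi=\sum_{w\in W(x,x')}g_\bw R_\bw,\qquad g_\bw\in\Kk_{x'}.
\]
We define $g_\bw$ for every arrow by the rule $g_{\zeta\bw}=\zeta^{-1}g_\bw$, so that each term depends only on $w$. The operators $R_\bw$ are semilinear for distinct isomorphisms of fields. By Dedekind's argument, $\phi$ determines the $g_\bw$.

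\begin{Prop}
The morphisms $\Pi_x\to\Pi_{x'}$ in $\Pc$ are exactly the sums $\phi$ that satisfy the following conditions for every arrow $\bw:x\to x'$.
\begin{enumerate}[\rm (I)]
\item The function $g_\bw/c_{P'|wP}$ is integral at every non-singular divisor.
\item For each root $\alpha$ that is singular for $x'$, the functions $\av g_\bw$ and $g_\bw+g_{\bs_\alpha\bw}$ are integral at $(\av)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The space of morphisms is $H=\varprojlim_k E_x(\Pi_{x'}/\fm^k\Pi_{x'})$, where $\fm$ is now the maximal ideal of $\Oo_{x'}$. As $E_x$ is exact, the transition maps are surjective and each term reduces modulo $\fm$ to $E_x(i_{P'}\,\sigma'_{\lambda'})$. This space has dimension $|W(x,x')|$, by Lemma~\ref{proj} and the geometric lemma. Hence $H$ is generated over $\Oo_{x'}$ by $|W(x,x')|$ elements. In particular, we may assume that $W(x,x')$ is non-empty.

A sum $\phi$ is linear over the $W(x,x)$-invariants in $\Oo_x$, whose maximal ideal defines the topologies of $\Pi_x$ and $\Pi_{x'}$. So $\phi$ belongs to $H$ as soon as it maps $\Pi_x$ into $\Pi_{x'}$. Thus $H$ contains a non-zero multiple of each $R_\bw$. Comparing ranks, we see that every element of $H$ is a sum $\phi$.

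Since $\Oo_{x'}$ is a unique factorization domain, $\phi$ maps $\Pi_x$ into $\Pi_{x'}$ if and only if the matrices $a_w=g_\bw[R_\bw]$ satisfy the conditions of Lemma~\ref{codim} at every divisor $\p$. There are three cases.

If $\p$ does not come from a reflection, the condition is (I), by Lemma~\ref{normalize}b.

Suppose $\p=(\av)$ comes from a reflection and $\alpha$ is not singular. Let $\bs$ lie above $s_\alpha$. By Lemmas~\ref{normalize}a and~\ref{reflections}a, the matrices $[R_\bw]$ and $[R_{\bs\bw}]\equiv[R_\bs][R_\bw]$ are linearly independent over the residue field of $\p$. Simple poles of $a_w$ and $a_{s_\alpha w}$ therefore cannot cancel, and the condition is that all $g_\bw$ be integral. As $c_{P'|wP}$ is a unit at $\p$, this is again (I).

Finally, if $\p=(\av)$ is singular, then $[R_{\bs_\alpha\bw}]\equiv[R_\bw]\not\equiv0$ modulo $\p$, and the condition is (II).
\end{proof}

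\section{Proof of Theorem~A: The Functor} \label{functor}

\subsection{} \label{anti}
For a sum $\phi=\sum g_\bw R_\bw$ from $x$ to $x'$, we define a sum from $x'$ to $x$ by
\begin{equation} \label{dagger}
 \phi^\dagger=c_P^{-1}\Big(\sum_w R_\bw^{-1}\,\bar g_\bw\Big)c_{P'}.
\end{equation}
This is independent of the choice of arrows because $\bar\zeta=\zeta^{-1}$ when $|\zeta|=1$. It is here that complex conjugation is needed. By (\ref{relations}), the operation is anti-linear, reverses composition and has square one. If we put $B_\bw=c_{P'|wP}R_\bw$, which is a unit times $J_{P'|wP}T_\bw$, then (\ref{cP}) gives
\begin{equation} \label{daggerB}
 (fB_\bw)^\dagger=B_{\bw^{-1}}\bar f,\qquad f\in\Kk_{x'}.
\end{equation}

\begin{Lem}
If $\phi$ is a morphism in $\Pc$, then so is $\phi^\dagger$.
\end{Lem}

\begin{proof}
We check the conditions of Proposition~\ref{residues}. Condition (I) says that the coefficients of $\phi$ with respect to the $B_\bw$ have poles only along singular divisors. Arrows and complex conjugation preserve the set of singular divisors. So (I) passes to $\phi^\dagger$, by (\ref{daggerB}).

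For (II), write $\phi^\dagger=\sum g'_{\bw^{-1}}R_{\bw^{-1}}$. Then
\[
 w(g'_{\bw^{-1}})=\bar g_\bw\,c_{P'}/c_{wP}.
\]
Let $\beta$ be singular for $x$, and put $\alpha=w\beta$. Each of $c_{P'}$ and $c_{wP}$ has a pole of order exactly one along $(\av)$. Hence $g'_{\bw^{-1}}$ has at most a simple pole along $(\beta^\vee)$. By Lemma~\ref{reflections}b we have $\bs_\beta\bw^{-1}=(\bs_\alpha\bw)^{-1}$, so
\[
 w\big(g'_{\bw^{-1}}+g'_{\bs_\beta\bw^{-1}}\big)=\frac{h_1+s_\alpha(h_2)}{c_{wP}},\qquad\text{where}\quad h_1=\bar g_\bw\,c_{P'},\quad h_2=\bar g_{\bs_\alpha\bw}\,c_{P'}.
\]
By (II) for $\phi$, the function $h_1+h_2$ has at most a simple pole along $(\av)$, and $(\av)^2h_2$ is integral there. The reflection $s_\alpha$ fixes $(\av)^2$ and acts trivially on the residue field. So $s_\alpha(h_2)-h_2$ also has at most a simple pole. The numerator therefore has at most a simple pole, and the quotient is integral at $(\av)$.
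\end{proof}

\subsection{}
For a $\Pc$-module $N$, let $N^\dagger(x)$ be the space of anti-linear functionals on $N(x)$, and let a morphism $\phi$ act on $N^\dagger$ by the adjoint of the action of $\phi^\dagger$ on $N$. By Lemma~\ref{anti}, this defines a $\Pc$-module $N^\dagger$. The functor $N\mapsto N^\dagger$ is exact, contravariant and anti-linear, and its square is isomorphic to the identity. We transport it to $\Rep(G)$ through the equivalence of \S\ref{morita}, so that
\[
 E(\pi^\dagger)\cong E(\pi)^\dagger.
\]
The same construction applies to each Levi subgroup.

\subsection{} \label{compatible}
Let $Q=LU_Q$ be a parabolic subgroup. If $x=(P,\sigma,\lambda)$ is a datum for $L$, then $x^Q=(PU_Q,\sigma,\lambda)$ is a datum for $G$, and $i_Q\,\Pi_x=\Pi_{x^Q}$. An arrow for $L$ is also an arrow for $G$. By (J1), the functor $i_Q$ takes the operator $fB_\bw$ for $L$ to the operator $fB_\bw$ for $G$. Hence (\ref{daggerB}) gives $i_Q(\phi^\dagger)=(i_Q\,\phi)^\dagger$.

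By second adjointness, $E_x(r_{\bar Q}\,\pi)=E_{x^Q}(\pi)$, and a morphism $\phi$ acts on the left side as $i_Q\,\phi$ acts on the right. It follows that $r_{\bar Q}(\pi^\dagger)\cong(r_{\bar Q}\,\pi)^\dagger$, naturally in $\pi$. As $Q$ is arbitrary, this is the first isomorphism in Theorem~A. Together with the two adjointness theorems, it gives natural bijections
\begin{align*}
 \Hom_G\big(\pi,(i_{\bar Q}\,\tau)^\dagger\big)&\cong\Hom_G(i_{\bar Q}\,\tau,\pi^\dagger)\cong\Hom_L\big(\tau,(r_Q\,\pi)^\dagger\big)\\
 &\cong\Hom_L(r_Q\,\pi,\tau^\dagger)\cong\Hom_G\big(\pi,i_Q(\tau^\dagger)\big).
\end{align*}
The second isomorphism now follows from Yoneda's lemma.

\section{Proof of Theorem~A: Irreducible Representations}

It remains to show that $\pi^\dagger\cong\pi$ for each irreducible $\pi$. By induction, we may assume this for all proper Levi subgroups.

\subsection{} \label{reduction}
We first reduce to the case in which the cuspidal support of $\pi$ is unitary up to a character of $G$. A reduction of this kind is used for graded Hecke algebras in \cite{BC}. We recall three results (\cite{Re, Wa, Au}, and \cite{BJ, Li} for covers).
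\begin{enumerate}[(i)]
\item \emph{Langlands classification.} If $\pi$ is not essentially tempered, there are a proper parabolic subgroup $Q$ and an irreducible $\tau$ such that $\pi$ is a quotient of $i_Q\,\tau$ and is the unique irreducible subrepresentation of $i_{\bar Q}\,\tau$.
\item \emph{Casselman's criterion.} If $\pi$ is essentially tempered and $\sigma_\lambda$ occurs in $r_P\,\pi$, then, modulo $\fa_G^*$, the element $\lambda$ is a non-negative combination of roots in $\Sigma(P)$.
\item \emph{Aubert's involution.} On the Grothendieck group of $\Rep(G)$, the operator $\sum_Q(-1)^{\dim\fa_L}\,i_Q\,r_Q$, summed over standard parabolic subgroups, is an involution. It takes $\pi$ to $\pm\hat\pi$ with $\hat\pi$ irreducible. A cuspidal representation occurs in $r_{\bar P}\,\pi$ if and only if it occurs in $r_P\,\hat\pi$.
\end{enumerate}

Suppose $\pi$ is not essentially tempered, and take $Q$ and $\tau$ as in (i). Then $\pi^\dagger$ embeds in $(i_Q\,\tau)^\dagger\cong i_{\bar Q}\,\tau$, so $\pi^\dagger\cong\pi$.

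The functors $i_Q$ and $i_{\bar Q}$ agree on Grothendieck groups. By \S\ref{compatible}, $\dagger$ therefore commutes with Aubert's involution. Thus $\pi^\dagger\cong\pi$ also when $\hat\pi$ is not essentially tempered.

Suppose finally that $\pi$ and $\hat\pi$ are both essentially tempered, and choose $x=(P,\sigma,\lambda)$ with $E_x(\pi)\neq0$. Then $\sigma_\lambda$ occurs in $r_{\bar P}\,\pi$ and in $r_P\,\hat\pi$. By (ii), $\lambda$ lies in two opposite cones modulo $\fa_G^*$, and so $\lambda\in\fa_G^*$.

Put $\A=\End(\Pi_x)$. If $I$ is the annihilator of the simple $\A$-module $E_x(\pi)$, then $I^\dagger$ is the annihilator of $E_x(\pi^\dagger)$. By \S\ref{morita}, it is enough to show that $I^\dagger=I$. Now $\A/I$ is a matrix algebra, so $I$ is also the annihilator of a simple left module. It is therefore enough to find on each finite-dimensional simple left $\A$-module a non-zero sesquilinear form such that
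\begin{equation} \label{invariant}
 \langle av,v'\rangle=\langle v,a^\dagger v'\rangle,\qquad a\in\A.
\end{equation}
Indeed, such a form is non-degenerate by simplicity.

\subsection{} \label{unitary}
We keep the assumption $\lambda\in\fa_G^*$ and write $\Oo$, $\Kk$ and $W$ for $\Oo_x$, $\Kk_x$ and $W(x,x)$. All the $\av$ vanish at $\lambda$. So if $\Sigma^+$ is the set of singular roots in $\Sigma(P)$, then
\[
 c_P^{-1}=\prod_{\alpha\in\Sigma^+}\av.
\]
Let $W^0$ be the group generated by the $s_\alpha$ with $\alpha$ singular. The set of singular roots is stable under $W$. Hence $W^0$ is a normal reflection subgroup of $W$ with positive system $\Sigma^+$, and $W=W^0\rtimes\Gamma$, where $\Gamma$ is the stabilizer of $\Sigma^+$. (This is the Knapp--Stein decomposition.) The relations $\bs_\alpha^2=1$ and $\bs_\alpha\bs_\beta\bs_\alpha=\bs_{s_\alpha\beta}$ of Lemma~\ref{reflections} imply the Coxeter relations. The $\bs_\alpha$ therefore generate a copy of $W^0$, which is normal in the group of arrows $x\to x$. We use it to identify $\Kk\rtimes W^0$ with an algebra of sums.

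The conditions of Proposition~\ref{residues} only link coefficients within a coset $W^0\gamma$. Hence
\[
 \A=\bigoplus_{\gamma\in\Gamma}\A^0R_{\bg},\qquad\text{where}\quad\A^0=\A\cap(\Kk\rtimes W^0).
\]
Apply Lemma~\ref{codim} to scalars, with $W^0$ in place of $W$. It shows that $\A^0$ consists of the elements of $\Kk\rtimes W^0$ that preserve $\Oo\subset\Kk$. By Galois theory, this means that
\[
 \A^0=\End_Z(\Oo),\qquad Z=\Oo^{W^0}.
\]
By Chevalley's theorem, $\Oo$ is free over $Z$. Let $\fn$ be the maximal ideal of $Z$ and put $C=\Oo/\fn\Oo$, so that $\A^0/\fn\A^0=\End_\cx(C)$.

The two-sided ideal $\fn\A=\A\fn$ acts nilpotently on every finite-dimensional module, and so it kills the simple ones. Conjugation by $R_{\bg}$ on $\End_\cx(C)$ is implemented by the natural action of $\gamma$ on $C$. Consequently, every finite-dimensional simple left $\A$-module has the form
\[
 C\otimes\rho,
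\]
where $\rho$ is an irreducible representation of the compact group of arrows above $\Gamma$, with $\rho(\zeta)=\zeta$. Here $\A^0$ acts on the first factor and $R_{\bg}$ acts by $\gamma\otimes\rho(\bg)$.

\subsection{} \label{form}
For $f,f'\in\Oo$, consider
\[
 \sum_{w\in W^0}w(c_Pf\bar f')=c_P\sum_{w\in W^0}\det(w)\,w(f\bar f').
\]
The last sum is anti-invariant under $W^0$, and hence divisible by $c_P^{-1}$. So the expression lies in $Z$. Its value at $\lambda$ defines a sesquilinear form on $C$. The form is not zero, since it takes the value $|W^0|$ when $f=c_P^{-1}$ and $f'=1$.

A change of variable in the sum shows that, for $g\in\Kk$ and $w\in W^0$, the adjoint of $g\,w$ is $c_P^{-1}w^{-1}\bar g\,c_P$. This agrees with (\ref{dagger}), so the form satisfies (\ref{invariant}) for $a\in\A^0$. Since $\Gamma$ fixes $c_P$ and $\lambda$ and normalizes $W^0$, the form is $\Gamma$-invariant, and $R_{\bg}^\dagger=R_{\bg}^{-1}$. Its tensor product with an invariant inner product on $\rho$ therefore satisfies (\ref{invariant}) for all $a\in\A$. This finishes the proof of Theorem~A. \qed

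\section{Two Applications}

\subsection{}
Part~b of the Corollary extends to all groups an irreducibility test that is used for $\GL_n(D)$ in \cite{LM}.

\begin{Prop}
Let $\tau$ be an irreducible representation of $L$.
\begin{enumerate}[a.]
\item Suppose the socle $\pi$ of $i_Q\,\tau$ is irreducible and has multiplicity one in $i_Q\,\tau$. Then $i_Q\,\tau$ is irreducible if and only if $\pi$ embeds in $i_{\bar Q}\,\tau$.
\item Suppose $i_Q\,\tau$ is multiplicity free. Then it is semisimple if it is isomorphic to $i_{\bar Q}\,\tau$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\pi$ be an irreducible subrepresentation of $i_Q\,\tau$ of multiplicity one. If $\pi$ embeds in $i_{\bar Q}\,\tau$, then it is a quotient of $i_Q\,\tau$, and hence a direct summand. In a, the complement has zero socle and so vanishes. The converse holds because $i_{\bar Q}\,\tau\cong(i_Q\,\tau)^\dagger$. In b, every irreducible subrepresentation is a direct summand, so the representation is semisimple.
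\end{proof}

\subsection{}
The corresponding statement for Jacquet modules needs no hypothesis on $Q$.

\begin{Prop}
Let $\pi$ be irreducible. Every irreducible subrepresentation or quotient of $r_Q\,\pi$ of multiplicity one is a direct summand. In particular, a multiplicity-free Jacquet module of an irreducible representation is semisimple.
\end{Prop}

\begin{proof}
By part~c of the Corollary, such a constituent is both a subrepresentation and a quotient. As it has multiplicity one, the composite of the two maps is non-zero.
\end{proof}

\section{Proof of Theorem~B}

We prove that linear dualities exist under the following hypothesis, and then check it for the groups in question.
\begin{enumerate}
\item[$(\ast)$] For every datum $x=(P,\sigma,0)$, the group $W(x,x)$ is generated by reflections and lifts to a subgroup of the group of arrows $x\to x$.
\end{enumerate}

\subsection{}
Assume $(\ast)$. Forgetting $P$ and $\lambda$, we may regard arrows as going between pairs $(M,\sigma)$. In each conjugacy class of pairs, choose a base pair, a lift as in $(\ast)$ for that pair, and one arrow from it to each of the other pairs. Call an arrow \emph{real} if, up to sign, it lies in the groupoid generated by these choices. There are exactly two real arrows above each $w$, and they differ by a sign. An arrow of order two above a reflection is real, so each $\bs_\alpha$ is real. For a Levi subgroup, we call an arrow real if it is real for $G$.

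Now define $\phi^\dagger$ by (\ref{dagger}), using only real arrows and omitting complex conjugation. This operation is well defined and linear. With linear functionals in place of anti-linear ones, the arguments of \S\ref{functor}, \S\ref{reduction} and \S\ref{unitary} apply without change. In \S\ref{form} we obtain a non-zero invariant bilinear form on $C$. To finish, we need one on $\rho$, viewed as a representation of $\Gamma$ through the lift.

For a Levi subgroup $L$, the group $W$ of \S\ref{unitary} is the pointwise stabilizer of $\fa_L$ in the corresponding group for $G$. By Steinberg's theorem it is again generated by reflections. As it preserves a lattice, it is a Weyl group. Carter showed that every element of a Weyl group is a product of two elements of order at most two \cite{Ca}, and hence is conjugate to its inverse. The same is then true of the quotient $\Gamma\cong W/W^0$. Thus $\rho$ is self-dual, as required.

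\subsection{}
For $G=\GL_n(D)$ we have $M=\prod\GL_{n_i}(D)$ and $\sigma=\bigotimes\sigma_i$, where we may take isomorphic factors to be equal. The group $W(x,x)$ is the product of the symmetric groups that permute equal factors. It is lifted by block permutation matrices, together with the corresponding permutations of the tensor factors.

For a quaternionic unitary group, all rational points lie in the identity component. We have $M=\prod\GL_{n_i}(D)\times G_0$ with $G_0$ of the same type as $G$, and $N_G(M)/M$ consists of the signed permutations that preserve the $n_i$. The $i$-th sign change is represented by an isometry $\epsilon_i$ of the $i$-th hyperbolic summand, with $\epsilon_i^2=\pm1$ on that summand. It commutes with the other factors of $M$.

After conjugating, we may assume that $\sigma_i=\sigma_j$ whenever $\sigma_j$ is isomorphic to $\sigma_i$ or to its conjugate by $\epsilon_i$. Then $W(x,x)$ is a product of symmetric and hyperoctahedral groups. When $\epsilon_i$ fixes $\sigma_i$, choose an intertwiner $t_i$ on the $i$-th tensor factor such that $(\epsilon_i,t_i)$ has order two, making the same choice for equal factors. These arrows commute with one another and are permuted by the block permutations. Together they give the required lift. \qed

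\section{Linear dualities do not always exist}

In this section $q$ denotes the order of the residue field of $F$.

\begin{Prop}
If $q\equiv1\pmod 3$, then there is a connected reductive $F$-group whose group of $F$-points has no linear duality.
\end{Prop}

\subsection{}
Let $X\cong(\mathbb Z/3)^2$ be the group of characters of $F^\times$ of order dividing three. Choose three distinct subgroups $X_1,X_2,X_3$ of order three, and let $F_i/F$ be the cyclic cubic extension attached to $X_i$.

Let $D$ be a central division algebra of degree three. The quotient of $D^\times$ by its principal units is $\mathbb F_{q^3}^\times\rtimes\langle\varpi_D\rangle$. Take a character of $\mathbb F_{q^3}^\times$ of order $3(q-1)$, extend it trivially to $\langle\varpi_D^3\rangle$, and induce to obtain a representation $\xi$ of $D^\times$. Modulo scalars, the image of $\xi$ is generated by ${\rm diag}(1,e^{2\pi i/3},e^{4\pi i/3})$ and a cyclic permutation. Thus $\xi$ is irreducible and $\xi\otimes(\eta\circ\nrd)\cong\xi$ for all $\eta\in X$. These isomorphisms are given by the operators $\xi(a)$, $a\in D^\times$, whose commutators define a non-degenerate alternating pairing on $X$. Taking determinants shows that no other character $\eta$ fixes $\xi$.

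Let $G$ be the kernel of
\[
 d:D^\times\times\prod_{i=1}^3\GL_{3i}(F_i)\longrightarrow F^\times,\qquad d(g)=\nrd(g_0)\prod_{i=1}^3N_{F_i/F}(\det g_i).
\]
The underlying algebraic group is connected, because $d$ is a primitive character. Let $M$ be the Levi subgroup on which $g_1,g_2,g_3$ are diagonal. For each $i$, choose a unitary character $\theta_i$ of the diagonal torus of $\GL_{3i}(F_i)$ whose $3i$ components are distinct and form a union of cosets of $X\circ N_{F_i/F}\cong X/X_i$. Let $\sigma$ be the restriction of $\tilde\sigma=\xi\otimes\theta_1\otimes\theta_2\otimes\theta_3$ to $M$. It is irreducible, as $M$ maps onto $D^\times$. Put $x=(P,\sigma,0)$.

By Schur's lemma, an element of the Weyl group fixes $\sigma$ if and only if it carries $\tilde\sigma$ to $\tilde\sigma\otimes(\eta\circ d)$ for some character $\eta$. Such an $\eta$ must lie in $X$, and each $\eta\in X$ arises from exactly one permutation. Hence $W(x,x)\cong X$. Its elements are represented by commuting even permutation matrices, together with operators $\xi(a)$. So the commutator pairing of the arrows is non-degenerate. In $\fa_{M,\cx}$, each non-trivial character of $X/X_i$ has multiplicity $i$, and no other non-trivial character of $X$ occurs.

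\subsection{}
\emph{Proof of Proposition.} As $W(x,x)$ has odd order, there are no singular roots. By Proposition~\ref{residues}, all the $R_\bw$ with source $x$ are isomorphisms in $\Pc$. The representations with cuspidal support $(M,\sigma)$ are therefore the finite-dimensional modules over $\A=\bigoplus_{w\in X}\Oo_xR_\bw$.

The $R_\bw$ span a copy of $M_3(\cx)$, so $\A=M_3(\cx)\otimes\B$ with $\B$ its centralizer. Choose a basis of $\fa_{M,\cx}$ made up of eigenvectors for $X$. Multiplying each by a suitable $R_\bw$, we obtain elements $y_j\in\B$, to which we assign the corresponding eigencharacters as \emph{weights}. The ordered monomials in the $y_j$ form a topological basis of $\B$. If $y$ and $y'$ are two of the $y_j$, of weights $\chi$ and $\chi'$, then
\[
 yy'=b(\chi,\chi')\,y'y,
\]
where $b$ is a non-degenerate alternating pairing on the dual of $X$.

A linear duality would give a linear equivalence between the finite-dimensional modules over $\B$ and those over its opposite. Both algebras are complete and local with residue field $\cx$, so they would be isomorphic. The graded algebra generated by the $y_j$ would then have a graded linear anti-automorphism. We show that this is impossible.

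Choose non-trivial characters $\chi_i$ of $X/X_i$ with $\chi_1\chi_2\chi_3=1$, and read indices modulo three. Then $\omega=b(\chi_i,\chi_{i+1})$ is a primitive cube root of unity, independent of $i$. Let $U_i$ be the span of the $y_j$ of weight $\chi_i$. An anti-automorphism would carry $U_1,U_2,U_3$ to spaces $U'_1,U'_2,U'_3$ of linear forms in the $y_j$, of dimensions $1,2,3$, such that
\[
 uu'=\omega^{-1}u'u,\qquad u\in U'_i,\quad u'\in U'_{i+1}.
\]
The coefficients of the $y_j^2$ show that $u$ and $u'$ involve disjoint sets of generators. The other coefficients then show that $b(\psi_i,\psi_{i+1})=\omega^{-1}$ whenever $\psi_i$ is the weight of a generator involved in $U'_i$.

These equations imply that the $\psi_i$ generate distinct subgroups and that $\psi_1\psi_2\psi_3=1$. In particular, each $U'_i$ involves only one weight $\psi_i$, which must have multiplicity at least $i$. Considering $i=3,2,1$ in turn, we find that $\psi_i=\chi_i^{\pm1}$. The three signs agree because $\psi_1\psi_2\psi_3=1$. But then $b(\psi_1,\psi_2)=\omega$, a contradiction. \qed

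\subsection{}
Finally, we show that for modular coefficients there need not be a duality of any kind.

\begin{Prop}
Suppose $F$ has residue characteristic $p>3$, and let $\ell>3$ be a prime dividing $q^2-q+1$. Then $G=G_2(F)$ has irreducible smooth representations $\pi$ and $\pi'$ over $\overline{\mathbb F}_\ell$ with $\Ext^1_G(\pi,\pi')\neq0$ and $\Ext^1_G(\pi',\pi)=0$.
\end{Prop}

\begin{proof}
The principal $\ell$-block of $G_2(\mathbb F_q)$ has cyclic defect group. In its Brauer tree, four edges meet at the non-unipotent vertex \cite{Sh}. The characters at this vertex are Deligne--Lusztig characters of the Coxeter torus. They are cuspidal, and so the four simple modules are cuspidal too. For distinct simple modules in such a block, $\Ext^1(S,S')\neq0$ exactly when $S'$ immediately follows $S$ in the cyclic order around a vertex (\cite{Al} Chap.~V). So there are cuspidal $S$ and $S'$ with $\Ext^1(S,S')\neq0$ and $\Ext^1(S',S)=0$.

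Let $K$ be a hyperspecial subgroup of $G$ and let $K_1$ be the kernel of $K\to G_2(\mathbb F_q)$. Write $\pi_S$ for the representation compactly induced from $S$. By Mackey's formula and cuspidality, the space of $K_1$-fixed vectors in $\pi_S$ is $S$. Every non-zero subrepresentation of $\pi_S$ has $S$ as a $K$-quotient. As $K_1$ is pro-$p$, it then contains $S$, and so $\pi_S$ is irreducible. Frobenius reciprocity gives
\[
 \Ext^1_G(\pi_S,\pi_{S'})=\Ext^1_K(S,\pi_{S'})=\Ext^1_{G_2(\mathbb F_q)}(S,S'),
\]
and likewise with $S$ and $S'$ exchanged. We may therefore take $\pi=\pi_S$ and $\pi'=\pi_{S'}$.
\end{proof}

\end{document}
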